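\documentclass[11pt, oneside]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H^1}
\newcommand{\ent}{\mathsf s}
\newcommand{\flx}{\mathsf g}
\newcommand{\eps}{\varepsilon}

\title[Large deviations with open boundaries]{Large deviations for the ASEP with open boundaries and defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a large deviation principle for the space-time height function of the asymmetric simple exclusion process (ASEP) in half space and on an interval, for every initial profile and all boundary rates allowing a positive current. The rate function is the one predicted by Bodineau and Derrida, and sees a reservoir only through its effective density.

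More generally, we allow arbitrary rates on finitely many bonds, near the boundary or in the bulk. This covers the slow bond problem and other systems whose stationary measures are unknown. We show that each such defect enters the rate function through a single convex function of the current. Away from phase coexistence, it follows that the stationary measure satisfies a large deviation principle governed by the quasi-potential. The proof uses no exact formulas. Its lower bound comes from a feedback control of the Poisson clocks along finitely many curves.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A great deal is now known about how a boundary changes the typical fluctuations of models in the Kardar--Parisi--Zhang class. The transition between GSE, GOE and Gaussian statistics found by Baik and Rains \cite{BR} has been carried over to positive temperature \cite{BBCW,IMS}, and a half space directed landscape has been constructed \cite{DaZ}. For the half space ASEP, He \cite{He} showed that the limit law of the boundary current is selected by one number, the effective density $\rho$ of the reservoir. This paper asks how a boundary changes the probability of an entire atypical evolution.

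Without a boundary, the question goes back to Jensen and Varadhan \cite{Jen,Var}. For the totally asymmetric process (TASEP), they showed that the evolutions with probability $e^{-O(N)}$ are weak solutions of the Burgers equation. They bounded this probability from above using the positive part of the entropy production, and matched the bound for special solutions. Quastel and Tsai \cite{QT} obtained a full large deviation principle for the TASEP on the line from determinantal formulas, with a relaxation of the Jensen--Varadhan functional as rate function. For the ASEP, a one point upper tail was computed in \cite{DZ}. Related work on conservation laws includes \cite{BBMN,DOW,Mar}.

Reservoirs make the problem richer, because they drive the system to a stationary state with a non-local free energy \cite{DLS}. Bodineau and Derrida \cite{BD} predicted the terms that they add to the dynamical rate function, by taking a limit of the weakly asymmetric theory. Bahadoran \cite{Bah} took a functional of this form as given and computed its quasi-potential, and related predictions for the current were obtained by Bethe ansatz \cite{dGE}. To our knowledge, the Bodineau--Derrida functional has not been derived from the particle system, even for the TASEP. Less is known once rates are changed on further bonds. For a single slow bond \cite{JL}, the hydrodynamics of the TASEP is understood \cite{Sep01,BSS}, but there is no formula even for the typical current.

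\subsection{Overview of results and proof}
We prove the prediction of Bodineau and Derrida (Theorem \ref{thm: main}). It is a special case of a large deviation principle with arbitrary finite defects (Theorem \ref{thm: defects}), which in turn gives the large deviations of the stationary measure (Theorem \ref{thm: static}).

A boundary differs from the bulk in two ways. In the bulk the current can only be lowered at a cost of order $N$, whereas a boundary or defect may also be made to pass more particles than it normally would. Moreover, near a general defect there is no known stationary measure to tilt. We define the costs of lowering and of raising the current by subadditivity, using one-sided events. To keep the height close to a target on both sides, we choose between these events adaptively. Explicit values are found only at the end, by applying the large deviation principle to a stationary process and to its time reversal. Since the results above do not cover $q>0$, the bulk is treated along with the boundary.

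Several ingredients have precedents. The view of a deviation as a collection of atypical paths is taken from the work of Das, Dauvergne and Vir\'ag on the directed landscape \cite{DDV}. Subadditivity was used for large deviations of the TASEP by Sepp\"al\"ainen \cite{Sep98}, and disjoint corridors were used in first passage percolation by Kesten \cite{Kes}. The solutions of zero cost are flux-limited solutions of the kind studied in \cite{IM}. Testing entropy production against a function of a difference of heights comes from \cite{DOW}. The passage to the stationary measure follows the Freidlin--Wentzell scheme, as in \cite{BG}.

\subsection{ASEP with reservoirs}
Let $X$ be $[0,\infty)$ or $[0,1]$. The \emph{bonds} are the integers in $NX$. Between two consecutive bonds is a site, which holds at most one particle. A particle crosses bond $i$ to the right at rate $\alpha_i>0$ and to the left at rate $\beta_i\geq0$, if its target is empty. Beyond an end bond lies a reservoir, which can always supply or accept a particle. For now we take $(\alpha_i,\beta_i)=(1,q)$ with $q\in[0,1)$, except that the left end bond has rates $(\alpha,\beta)$ and the right one, if present, has rates $(\alpha',\beta')$. We call these reservoirs \emph{standard}.

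The \emph{effective density} $\rho$ is the solution in $(0,1)$ of
\begin{equation}\label{eq: rho}
\alpha=(1-q)\rho+\frac{\beta\rho}{1-\rho},
\end{equation}
and $\rho=1$ if there is none. In the same way $(\alpha',\beta')$ defines an effective density of holes $\rho'$.

The \emph{height function} $H(\tau,i)$ increases or decreases by one when a particle crosses bond $i$ to the right or left, and $H(\tau,i-1)-H(\tau,i)$ is the occupation of the site in between. We set
\[
H_N(t,x)=\frac1N H\Big(\frac{Nt}{1-q},Nx\Big),\qquad (t,x)\in[0,T]\times X,
\]
interpolated linearly in $x$. A \emph{profile} is a Lipschitz function of $x$ with slopes in $[-1,0]$. We assume that $H_N(0,\cdot)$ is deterministic and converges to a profile $h_0$. Convergence and large deviation principles refer to the topology of uniform convergence on compact sets.

Let $f(u)=u(1-u)$ and $\ent(u)=u\log u+(1-u)\log(1-u)$, and let $\flx'=\ent'f'$. A Lipschitz function $h$ is a \emph{weak solution} if its density $u=-\partial_xh$ lies in $[0,1]$ and $\partial_th=f(u)$ almost everywhere. With $Z=\partial X$ and $\Omega=(0,T)\times(X\setminus Z)$, let
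\begin{equation}\label{eq: JV}
\mu_h=\partial_t\ent(u)+\partial_x\flx(u),\qquad
I_{JV}(h)=\sup\{\langle\mu_h,\chi\rangle:\chi\in C_c^\infty(\Omega),\ 0\leq\chi\leq1\}.
\end{equation}
We set $I_{JV}(h)=\infty$ if $h$ is not a weak solution. The boundary cost of Bodineau and Derrida can be written as
\[
B_\rho(u)=\int_\rho^u\frac{(f(u)-f(w))^+}{f(w)}\,dw\quad(u\geq\rho),\qquad
B_\rho(u)=\int_u^\rho\frac{(f(w)-f(u))^+}{f(w)}\,dw\quad(u\leq\rho).
\]

\begin{theorem}\label{thm: main}
If $I_{JV}(h)<\infty$, then for almost every $t$ the density exists at each end of $X$, as a one-sided derivative of $-h(t,\cdot)$. With standard reservoirs, $H_N$ satisfies a large deviation principle at speed $N$ with good rate function
\[
I(h)=I_{JV}(h)+\int_0^TB_\rho(u(t,0))\,dt+\int_0^TB_{\rho'}(1-u(t,1))\,dt
\]
if $h(0,\cdot)=h_0$ and $I_{JV}(h)<\infty$, and $I(h)=\infty$ otherwise. The last integral is absent in half space.
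\end{theorem}

\begin{corollary}\label{cor: current}
Start the half space ASEP from the empty configuration. The number of particles at time $\tau/(1-q)$, divided by $\tau$, satisfies a large deviation principle at speed $\tau$. The rate function $b$ is infinite outside $[0,\frac14]$, and for $a=u(1-u)$ with $0\leq u\leq\frac12$,
\[
b(a)=\begin{cases}
\rho-u+a\log\dfrac{u(1-\rho)}{\rho(1-u)}&\text{if }u\leq1-\rho,\\[2ex]
1-2u-2a\log\dfrac{1-u}{u}&\text{if }u\geq1-\rho,
\end{cases}
\]
where the logarithmic terms vanish if $a=0$.
\end{corollary}

\begin{remark}
The three regimes of \cite[Theorem 1.1]{He} are visible here. If $\rho<\frac12$, then $1/b''(f(\rho))=\rho(1-\rho)(1-2\rho)$ is the Gaussian variance found there. If $\rho>\frac12$ or $\rho=\frac12$, then $\tau b(\frac14-2^{-4/3}\tau^{-2/3}s)$ tends to $\frac43s^{3/2}$ or $\frac23s^{3/2}$, the tail exponents of $F_{GSE}$ and $F_{GOE}$. We do not need the assumption $\beta<\alpha$ made in \cite{He}.
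\end{remark}

\subsection{General boundaries and defects}
We now also allow $X=\R$, and let $Z\subset X$ be any finite set containing $\partial X$. Its elements are called \emph{defects}. Around each bond $\lfloor Nz\rfloor$ with $z\in Z$ we place a finite pattern of rates $\alpha_i>0$, $\beta_i\geq0$, which is arbitrary but does not depend on $N$. These bonds, including any end bonds, are \emph{exceptional}. All others have rates $(1,q)$. We define $I_{JV}$ by \eqref{eq: JV} with this $Z$.

The \emph{local system} of $z$ is the ASEP on a line or half line carrying only the pattern of $z$, moved to the origin. Its \emph{step} configuration is full to the left of bond $0$ and empty to the right.

Let $A_u(t,x)=f(u)t-ux$. For $0\leq u_+<u_-\leq1$, the \emph{antishock} $A_{u_-,u_+}=\max(A_{u_-},A_{u_+})$ has density $u_-$ to the left and $u_+$ to the right of the line $x=vt$. It equals $at$ on this line, where
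\[
v=1-u_--u_+,\qquad a=u_-u_+.
\]
We say that $h$ has a \emph{source} at $p=(t,z)$ if $h(p+y)=h(p)+A_{1-u,u}(y)+o(|y|)$ for some $u<\frac12$. This means that characteristics leave the defect on every side.

\begin{theorem}\label{thm: defects}
Start the local system of $z$ from the step. The net number of particles crossing bond $0$ by time $\tau/(1-q)$, divided by $\tau$, satisfies a large deviation principle at speed $\tau$. Its rate function $b_z$ is convex, is finite exactly on $[0,\frac14]$, and has a unique zero $a_z$.

In the full system, $H_N$ satisfies a large deviation principle at speed $N$ with good rate function
\[
I(h)=I_{JV}(h)+\sum_{z\in Z}\int_0^Tc_z(t)\,dt,\qquad
c_z(t)=\begin{cases}b_z(\partial_th(t,z))&\text{if $(t,z)$ is a source},\\ \displaystyle\min_{a\geq\partial_th(t,z)}b_z(a)&\text{otherwise},\end{cases}
\]
if $h(0,\cdot)=h_0$ and $I_{JV}(h)<\infty$, and $I(h)=\infty$ otherwise.
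\end{theorem}

Thus one observable, for one initial condition, determines the effect of a defect on every macroscopic evolution. A current above $a_z$ must always be paid for. A current below $a_z$ is paid for only when the defect is what causes it.

\subsection{Stationary measures}
Let $X=[0,1]$, so that the process has a unique stationary measure $\pi_N$. Here we regard profiles modulo constants, with the quotient of the supremum norm. Let $a_*=\min_za_z$ be attained at $z_*$, and write $a_*=f(u_*)$ with $u_*\leq\frac12$. Let $\varphi_*$ be the profile with density $1-u_*$ to the left of $z_*$ and $u_*$ to the right.

\begin{theorem}\label{thm: static}
Suppose that $a_*=\frac14$ or that $z_*$ is unique. Under $\pi_N$, the rescaled height profile satisfies a large deviation principle at speed $N$ with rate function
\[
V(\varphi)=\lim_{\eps\downarrow0}\,\inf\{I(h):T>0,\ h(0,\cdot)=\varphi_*,\ \|h(T,\cdot)-\varphi\|<\eps\},
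\]
where $I$ is the rate function of Theorem \ref{thm: defects} with $h_0=\varphi_*$.
\end{theorem}

\begin{remark}
For standard reservoirs and no other defects, the stationary rate function was computed in \cite{DLS} from the matrix product ansatz. Theorem \ref{thm: static} requires no such structure. We do not treat the stationary measure at coexistence, where several defects share a value $a_*<\frac14$. Theorems \ref{thm: main} and \ref{thm: defects} have no such restriction.
\end{remark}

\subsection{Outline}
Section \ref{sec: det} is deterministic, and describes the functions which can have finite cost. Section \ref{sec: local} contains the estimates on the particle system. In Section \ref{sec: ldp} we prove a large deviation principle whose rate function is not yet explicit. It is identified in Section \ref{sec: ident}, and Section \ref{sec: static} treats the stationary measure.

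\subsection{Notation}
Let $L(v)=\max_{u\in[0,1]}(f(u)-uv)$. This is a convex $C^1$ function on $\R$, equal to $(1-v)^2/4$ on $[-1,1]$, and $L'(f'(u))=-u$. The step has profile $\varphi^\vee(x)=\max(-x,0)$, the largest profile vanishing at $0$. For $s<t$, let
\[
d((s,x'),(t,x))=(t-s)L\Big(\frac{x-x'}{t-s}\Big),\qquad S_t\varphi(x)=\min_{x'\in X}\big(\varphi(x')+d((0,x'),(t,x))\big).
\]
For $s=t$ we set $d=\varphi^\vee(x-x')$. The minimum in the Hopf--Lax operator $S_t$ is attained with $|x-x'|\leq t$. We write $\cH$ for one-dimensional Hausdorff measure, and $\mathcal P_a$ for the set of profiles $\psi$ with $\psi(0)=0$ and $f(-\psi')\geq a$ almost everywhere.

Reflecting space and exchanging particles with holes sends $h(t,x)$ to $h(t,-x)-x$ and turns a right end into a left end. We therefore discuss only left ends.

\section{Subsolutions and their blow-ups}\label{sec: det}
In this section, we show that for a large class of functions, the failure of the Hopf--Lax formula is accounted for by short antishocks placed along finitely many curves.

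\subsection{Paths}
A Lipschitz function $h$ is a \emph{subsolution} if $u=-\partial_xh\in[0,1]$ and $0\leq\partial_th\leq f(u)$ almost everywhere. Since $f$ is concave, this class is preserved by mollification and by locally uniform limits. Mollifying shows that
\begin{equation}\label{eq: two point}
h(p')-h(p)\leq d(p,p')
\end{equation}
whenever $p'$ is not earlier than $p$.

A \emph{path} is a $1$-Lipschitz function $\gamma$ from a time interval to $X$. Its \emph{slack} is
\[
\sigma_\gamma(t)=L(\gamma'(t))-\frac{d}{dt}h(t,\gamma(t)),
\]
which lies in $[0,1]$ for almost every $t$. For $p=(t,x)$ with $t>0$, define
\[
e_h(p,r)=S_r[h(t-r,\cdot)](x)-h(p)\geq0,\qquad D(p)=\liminf_{r\downarrow0}\frac{e_h(p,r)}r.
\]
By Jensen's inequality, $e_h(p,r)$ is the least total slack of a path of duration $r$ ending at $p$. Since $L$ is strictly convex on $[-1,1]$, a path without slack is straight.

\begin{lemma}\label{lem: path}
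Let $h$ be a subsolution, $p=(t,x)$, $0\leq t_0<t$ and $\eps\in(0,1)$. There is a path $\gamma$ on $[t_0,t]$ ending at $p$ such that
\[
\int_{\{s:\,D(s,\gamma(s))<\eps\}}\sigma_\gamma(s)\,ds\leq2\eps(t-t_0).
\]
\end{lemma}
\begin{proof}
Let $r_0=\eps(t-t_0)$. Let $K$ be the set of points $p'$ with time at least $t_0+r_0$ such that $e_h(p',r)\geq\eps r$ for all $r\leq r_0$. It is closed and contained in $\{D\geq\eps\}$. For $0<\eta<r_0$, put
\[
\chi_\eta=\min\big(1,(\operatorname{dist}(\cdot,K)/\eta-1)^+\big),\qquad \Lambda_\eta(\gamma)=\int\chi_\eta(s,\gamma(s))\sigma_\gamma(s)\,ds.
\]
The functional $\Lambda_\eta$ is lower semicontinuous under uniform convergence, because $L$ is convex and the derivatives of $\gamma$ and of $h(s,\gamma(s))$ converge weakly. So there is a smallest $s\in[t_0,t]$ such that some path on $[s,t]$ ending at $p$ has $\Lambda_\eta\leq\eps(t-s)$.

Suppose $s\geq t_0+r_0$. If this path starts outside $K$, we can prolong it backwards by a segment of some duration $r\leq r_0$ and total slack less than $\eps r$. If it starts in $K$, we can prolong it by a constant path of duration $\eta$, on which $\chi_\eta=0$. Both contradict minimality, so $s<t_0+r_0$. Prolonging by a constant path gives $\gamma_\eta$ on $[t_0,t]$ with $\Lambda_\eta(\gamma_\eta)\leq2\eps(t-t_0)$.

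Let $\gamma$ be a limit point as $\eta\downarrow0$. The functions $\chi_\eta$ increase to the indicator of $K^c$. Hence $\Lambda_{\eta'}(\gamma)\leq2\eps(t-t_0)$ for each $\eta'$, and monotone convergence finishes the proof.
\end{proof}

\subsection{Blow-ups}
Call a subsolution \emph{tame} if $\cH(\{D\geq\eps\})<\infty$ for all $\eps>0$. At an interior point of differentiability $D=f(u)-\partial_th$, so a tame subsolution is a weak solution. A \emph{blow-up} of $h$ at $p$ is a limit point of $(h(p+r\,\cdot)-h(p))/r$ as $r\downarrow0$. It is a subsolution on a plane or half plane.

\begin{lemma}\label{lem: blow up}
Let $h$ be tame and let $\Gamma$ be a path. For almost every $t$ the following holds, with $p=(t,\Gamma(t))$, $v=\Gamma'(t)$ and $a=\frac d{dt}h(t,\Gamma(t))$.
\begin{enumerate}
\item If $D(p)>0$, there is an antishock with parameters $(v,a)$, and it is the only blow-up at $p$.
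\item If $\Gamma$ is constant and $D(p)=0$, every blow-up has the form $\psi(x)+at$ with $\psi\in\mathcal P_a$. If $\Gamma$ is the left end of $X$, the only blow-up is $A_u$, where $f(u)=a$ and $u\geq\frac12$.
\end{enumerate}
\end{lemma}
\begin{proof}
A Borel set of finite $\cH$ measure has density zero at $\cH$-almost every point outside it \cite[Theorem 6.2]{Mat}. So we may assume that for all rational $\eps>0$, the part of $\{D\geq\eps\}$ off the graph of $\Gamma$ has density zero at $p$. In case (2), we may assume this for all of $\{D\geq\eps\}$.

Let $k$ be a blow-up, so that $k(s,vs)=as$ for all $s\in\R$. Let $C(y,r)$ be the cone swept out by paths of duration $r$ ending at $y$. By Lemma \ref{lem: path},
\[
e_h(y,r)\leq2\eps r+\cH(\{D\geq\eps\}\cap C(y,r)).
\]
Rescaling gives $e_k(y,r)=0$ whenever $C(y,r)$ misses the line $x=vt$. In case (2) it gives $e_k\equiv0$.

(1) For some rational $\eps,r_0>0$, the time $t$ belongs to the set of $s$ such that $e_h((s,\Gamma(s)),r)\geq\eps r$ for all $r\leq r_0$. We may assume it is a Lebesgue density point of this set. Then $e_k(\cdot,r)\geq\eps r$ on the whole line, for all $r$. As $e_k$ is $1$-Lipschitz in space, $e_k(y,r)>0$ for every $y$ once $r$ is large.

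Take $y$ off the line. A path without slack can be continued backwards from $y$ as long as it stays off the line, and we have just seen that it cannot be continued forever. It is therefore a segment, with some velocity $f'(u)$, starting at a point $(s,vs)$. By \eqref{eq: two point}, $s$ minimizes $s'\mapsto as'+d((s',vs'),y)$, and the minimum is $k(y)$. Differentiating gives $a=f(u)-uv$, and then $k(y)=A_u(y)$. To the right of the line $f'(u)>v$, so $u$ is the smaller of two distinct roots of this quadratic equation. To the left it is the larger root. At an end of $X$ we have $v=0$, and the other root is $1-u$.

(2) Every point $y$ is the end of an infinite ray without slack, with some velocity $f'(u)$. Apply \eqref{eq: two point} from a point on this ray to any $y'$, and send the first point to infinity. As $L$ is $C^1$, we get
\[
k(y')\leq k(y)+A_u(y'-y).
\]
Taking $y'=(s,0)$ with $s\to\pm\infty$ shows that $f(u)=a$. The same inequality now shows that $k-at$ does not depend on time. On a half plane the ray must have $f'(u)\leq0$, so $u\geq\frac12$ is the same for all $y$, and $k=A_u$.
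\end{proof}

At a source we have $D=\frac14-a>0$. So for almost every $t$, the point $(t,z)$ is a source if and only if $D(t,z)>0$.

\subsection{Cells}\label{sec: cells}
A \emph{model} is one of the following functions, together with its label:
\begin{itemize}
\item an antishock, labelled as a \emph{bulk source};
\item an antishock with $v=0$, labelled as a \emph{source at $z$};
\item a function $\psi(x)+at$ with $\psi\in\mathcal P_a$, labelled as \emph{passive at $z$}. Here we set $v=0$.
\end{itemize}
Every model satisfies $A(y+(s,vs))=A(y)+as$. Suppose that each model has a \emph{cost} $c(A)\geq0$, which is a bounded Borel function of the label, $v$ and $a$. The costs will be specified in Section \ref{sec: costs}.

A \emph{network} is a finite list $\Gamma=(\Gamma_i)$ of paths on $[0,T]$ which begins with the constant paths $z\in Z$. Let $h$ be tame. Let $T_i$ be the set of times at which $\Gamma_i$ differs from all earlier paths of the list, and either lies in $Z$ or has $D>0$. Lemma \ref{lem: blow up} assigns a label and a pair $(v,a)$ to almost every such time, and hence a cost. Define
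\begin{equation}\label{eq: abstract}
c(h;\Gamma)=\sum_i\int_{T_i}c\,dt,\qquad \cI(h)=\sup_\Gamma c(h;\Gamma),
\end{equation}
and let $\cI(h)=\infty$ if $h$ is not a tame subsolution. The contribution of the defects does not depend on $\Gamma$. We write $\cI_{\rm bulk}(h)$ for the rest.

Let $\delta=T/m$ and $t_j=j\delta$, and call $[t_j,t_{j+1}]$ a \emph{row}. Fix $W\geq2$ and $\eps\in(0,1)$. A \emph{cell} consists of a base point $p=(t_j,x)$ and a model. Its \emph{segment} joins $p$ to $p+(\delta,v\delta)$, and its \emph{box} is the part of the row within distance $W\delta$ of $x$. A path \emph{follows} the cell if it is within $3\eps\delta$ of the segment at both ends of the row.

\begin{lemma}\label{lem: cells}
Let $h$ be tame and $\Gamma$ a network. There is a compact family of models on which $c$ is continuous, and for each large $m$ a collection of cells with models in this family, such that:
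\begin{enumerate}
\item On each box, $h=h(p)+A(\cdot-p)+o(\delta)$, uniformly as $m\to\infty$.
\item Each row has at most $|\Gamma|$ cells, and their boxes are disjoint. A cell labelled by $z$ is based at $z$, and apart from this no box meets a defect.
\item The sum of $\delta c(A)$ over the cells is within $\eps$ of $c(h;\Gamma)$. The same holds for the bulk parts alone.
\item The rows lacking a cell at some defect have total duration at most $\eps$.
\item For each $i$, outside the rows in which it follows a source cell, $\Gamma_i$ spends time at most $\eps$ in $\{D>0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Split the times of each defect according to their label. We obtain finitely many pieces, each consisting of a path and a set of times, with disjoint graphs. By the theorems of Lusin and Egorov, we can discard a set of times of arbitrarily small measure so that each piece has a compact time set $K$ with the following properties. The functions $v$, $a$ and $c$ are continuous on $K$. The difference quotients of the path converge uniformly on $K$. The distance from the rescalings of $h$ to the set of models allowed by Lemma \ref{lem: blow up} tends to zero uniformly on $K$. These models form the compact family.

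For each piece and each row meeting $K$, choose a time of $K$ in the row. Take a cell whose segment lies on the tangent line at that time, with a model nearest to $h$ on scale $\delta$. This gives (1). The graphs are disjoint compact sets, and the bulk ones avoid the defects, which gives (2). The total duration of the rows meeting $K$ tends to the measure of $K$, which gives (3) and (4).

For (5), let $U\subset K$ be the set of times at which $\Gamma_i$ agrees with the path of a source piece. If $U$ fills a fraction at least $1-\eps$ of a row, the two paths are within $2\eps\delta$ at its ends, so $\Gamma_i$ follows the cell. By the Lebesgue density theorem, the part of $U$ in the other rows has measure tending to zero.
\end{proof}

We will use the following consequence twice. Suppose that a path $\gamma$ given by Lemma \ref{lem: path} with $t_0=0$ is extended to $[0,T]$ and included in $\Gamma$. Then, on its original time interval,
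\begin{equation}\label{eq: slack}
\int_{\text{rows where $\gamma$ follows no source cell}}\sigma_\gamma\,ds\leq(2T+1)\eps.
\end{equation}

\section{Large deviations: Local estimates}\label{sec: local}
In this section, we define the costs of the models and prove the estimates on the particle system that we need. Except in Lemma \ref{lem: super}, we work with the homogeneous ASEP on the line or with the local system of one defect, and the scale $N$ may be any positive real number. We do not display roundings of positions to the lattice. We also ignore leftover time intervals of bounded microscopic length, since the probability that a given clock rings $\eta N$ times in such an interval decays faster than any exponential.

\subsection{Graphical construction}
Give bond $i$ two Poisson clocks, of rates $\alpha_i$ and $\beta_i$. When they ring, $H(i)$ is replaced respectively by
\[
\min(H(i-1),H(i+1)+1)\qquad\text{or}\qquad\max(H(i-1)-1,H(i+1)),
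\]
with missing neighbours omitted. We allow heights to be shifted by a real constant. The dynamics commutes with such shifts and preserves the order of height functions. Adding rings of the first kind, or deleting rings of the second kind, can only raise $H$. The word \emph{increasing} refers to this order on the clocks. By the Harris inequality, increasing functions are positively correlated.

Let $\PP'$ be the law under which all exceptional bonds have rates $(1,0)$. Fix $C_0\geq\max_i\alpha_i/(1-q)$ such that, up to time $N/(1-q)$, the relative entropy of $\PP'$ with respect to $\PP$ is at most $C_0N$.

For an integer $R\geq1$, call $[x-R,x+R]$ the \emph{window} of $x$. Given a profile $\varphi$ and $t\leq1$, let $\Phi_N^-[\varphi](t,x)$ be the infimum of $H_N(t,x)$ over all clocks outside the window and all initial heights which are at least $\varphi$ in the window. Let $\Phi^+_N[\varphi](t,x)$ be the corresponding supremum over initial heights at most $\varphi$. Both are increasing functions of the clocks in the window.

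For the outside of the window to influence $x$, about $RN$ consecutive bonds must ring in order. This has probability at most $(C/R)^{RN}$ for large $N$. We fix $R$ so large that the following holds under both $\PP$ and $\PP'$. On any bounded set, $\Phi_N^-[\varphi]$, $\Phi_N^+[\varphi]$ and the height function started from $\varphi$
\begin{equation}\label{eq: locality}
\text{agree up to $O(1/N)$, except with probability $O(e^{-(C_0+1)N})$.}
\end{equation}
All our rates will be at most $C_0$, so this error will not affect them.

We use the hydrodynamic limit of the homogeneous ASEP \cite{Rez}: starting from a product measure with a given density profile, the empirical density converges to the entropy solution of $\partial_tu+\partial_xf(u)=0$. For a profile with finitely many particles, the height counts the particles to the right, so $H_N(t,\cdot)\to S_t\varphi$ in probability. Order preservation and \eqref{eq: locality} extend this to all deterministic initial data. Profiles on a window form a compact set modulo constants, and the change in height is bounded by a number of rings. So for the homogeneous ASEP and every $\theta>0$,
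\begin{equation}\label{eq: hydro}
\sup_\varphi\E\exp\Big(\theta\sup_{|x|\leq2}\big|\Phi_N^\pm[\varphi](1,x)-S_1\varphi(x)\big|\Big)\longrightarrow1.
\end{equation}

\subsection{Two block arguments}
\begin{lemma}\label{lem: super}
In the full system, for all $\eta,M,C>0$ and all large $N$, with probability at least $1-e^{-CN}$ the function $H_N$ is within $\eta$ of a subsolution on $\{|x|\leq M\}$.
\end{lemma}
\begin{proof}
Take a segment from $p$ to $p'$ with velocity $v\in[-1,1]$ which avoids the defects. Cut it into pieces of duration $\ell/N$, with $\ell$ large and fixed. The increment of $H$ along a piece is at most a copy of $\ell\Phi_\ell^+[\varphi^\vee](1,v)$. These copies are independent and have exponential moments. Since $S_1\varphi^\vee=L$, their means are $\ell(L(v)+o(1))$ as $\ell\to\infty$, by \eqref{eq: hydro}. So their sum exceeds $N(d(p,p')+\eta)$ with probability at most $e^{-cN}$.

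There are $c'N$ horizontal translates of the segment, within distance $\eta$, for which these sums use disjoint sets of clocks. If $H_N(p')-H_N(p)>d(p,p')+3\eta$, all of the sums are too large, which has probability at most $e^{-cc'N^2}$.

The smallest profile vanishing at $0$ is $\min(-x,0)$, and it is fixed by $S_1$. The same argument with $\Phi^-$, and a union bound over pairs of integer microscopic times, shows that for fixed $x\notin Z$ we have $H_N(t',x)\geq H_N(t,x)-3\eta$ for all $t<t'$, except with superexponentially small probability.

Finally, consider any sequence of height functions satisfying these inequalities with $\eta\to0$, on finite sets of segments and points which increase to dense sets. It is asymptotically equicontinuous. Its limit points are nondecreasing in time and satisfy $\partial_th\leq\min_{|v|\leq1}(L(v)+uv)=f(u)$ almost everywhere. Hence finitely many of the inequalities imply the claim.
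\end{proof}

For lower bounds on the height we count sequences of blocks. Work on scale $\ell$, and let $k$ be a subsolution for times in $[0,n]$. Using the clocks of the time interval $[j,j+1]$, define the losses
\[
\lambda_{j,i}=\sup_{x\in[i,i+1]}\big(k(j+1,x)-\Phi_\ell^-[k(j,\cdot)](1,x)\big)^+.
\]

\begin{lemma}\label{lem: blocks}
Let $\eta>0$ and $\theta=\eta^{-1}\log(2e(2R+1))$. Let $\QQ$ be obtained from $\PP$ by conditioning the clocks of each interval $[j,j+1]$ on an increasing event, possibly the trivial one. Suppose that
\begin{equation}\label{eq: block hyp}
\E_\QQ e^{\theta\lambda_{j,i}}\leq2e^{\theta\eta}
\end{equation}
for all $i,j$, and that $H_\ell(0,\cdot)\geq k(0,\cdot)$. Then for each $i$, with $\QQ$-probability at least $1-e^{-n}$, we have $H_\ell(n,\cdot)\geq k(n,\cdot)-2\eta n$ on $[i,i+1]$. If $\ell\geq\ell_0(\eta)$, then \eqref{eq: block hyp} holds automatically for blocks whose windows contain no exceptional bond.
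\end{lemma}
\begin{proof}
Let $m_{j,i}$ be the supremum of $k(j,\cdot)-H_\ell(j,\cdot)$ on $[i,i+1]$. By the definition of $\Phi^-$,
\[
m_{j+1,i}\leq\lambda_{j,i}+\max_{|i'-i|\leq R}m_{j,i'}.
\]
So $m_{n,i}$ is at most the largest of $(2R+1)^n$ sums, each of $n$ independent losses. By Markov's inequality it exceeds $2\eta n$ with probability at most $(2(2R+1)e^{-\theta\eta})^n=e^{-n}$. Losses are decreasing functions of the clocks, so the last statement follows from the Harris inequality and \eqref{eq: hydro}.
\end{proof}

Take $\QQ=\PP$, fix $\ell$, let $N=n\ell$, and let $k$ be a rescaled Hopf--Lax solution. We find that for each $\eps>0$ there is $\kappa_\eps>0$ such that, for the homogeneous ASEP, all $\varphi$ and all large $N$,
\begin{equation}\label{eq: concentration}
\PP\big(\Phi_N^-[\varphi](1,0)\leq S_1\varphi(0)-\eps\big)\leq e^{-\kappa_\eps N}.
\end{equation}

\subsection{The costs}\label{sec: costs}
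We say that events $E_N(\eta)$, growing with $\eta$, \emph{have rate $c$} if both the lower and the upper limit of $-\frac1N\log\PP(E_N(\eta))$ as $N\to\infty$ tend to $c$ as $\eta\downarrow0$. Let $G_N$ be the rescaled height function started from the step.

\begin{lemma}\label{lem: slow}
Let $|v|\leq1$ and $a\geq\varphi^\vee(v)$, with $v=0$ if there is a defect. The events $\{G_N(1,v)\leq a+\eta\}$ have a rate, denoted by $c_0(v,a)$ in the homogeneous case and by $b_z^-(a)$ for the defect $z$. It is at most $C_0$, lower semicontinuous, and convex and nonincreasing in $a$.
\end{lemma}
\begin{proof}
If the first clock at bond $0$ never rings, nothing moves. This gives the bound $C_0$. Restarting from a step with the same height at the point $(t,vt)$ can only raise the height function. Restarting repeatedly, for large fixed $\ell$, gives
\[
\limsup_{N\to\infty}-\frac1N\log\PP(G_N(1,v)\leq a+2\eta)\leq-\frac1\ell\log\PP(G_\ell(1,v)\leq a+\eta).
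\]
So the rate exists. Using two values of $a$ in given proportions of the restarts proves convexity. The other properties follow from the definition and the Lipschitz bound in space.
\end{proof}

For $a\in[0,\frac14]$ and $\psi\in\mathcal P_a$, consider the increasing event
\[
F_N(\psi,a,\eta)=\{\Phi_N^-[\psi](1,x)\geq\psi(x)+a-\eta\text{ for all }|x|\leq R+1\}.
\]
The next lemma says that the cost of raising the current through a defect does not depend on the surrounding profile.

\begin{lemma}\label{lem: fast}
For the defect $z$, the events $F_N(\psi,a,\eta)$ have a rate $b_z^+(a)$, which is the same for all $\psi\in\mathcal P_a$. It is at most $C_0$, lower semicontinuous, convex and nondecreasing.
\end{lemma}
\begin{proof}
Under $\PP'$, the height function dominates that of the homogeneous ASEP on the line, started from an extension of $\psi$ in $\mathcal P_a$. Since $\psi+at$ is a subsolution, $S_1\psi\geq\psi+a$, and so $\PP'(F_N)\to1$. The entropy inequality gives $\PP(F_N)\geq e^{-N(C_0+o(1))}$.

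Let $\psi,\widetilde\psi\in\mathcal P_a$, let $\ell$ be large, and let $N=n\ell$. Let $\psi_n$ agree with $\psi$ for $|x|\leq2R+1$, and have the same slopes as $n\widetilde\psi(\cdot/n)$ elsewhere. Then $\psi_n\in\mathcal P_a$, and $\psi_n$ is within $2R+1$ of $n\widetilde\psi(\cdot/n)$. Apply Lemma \ref{lem: blocks} with $k=\psi_n+at$, conditioning every time interval on $F_\ell(\psi,a,\eta)$. Blocks inside $[-R-1,R+1]$ have loss at most $\eta$, and the windows of the other blocks avoid the defect. Together with \eqref{eq: locality}, this gives for large $n$
\[
\PP(F_N(\widetilde\psi,a,3\eta))\geq\tfrac12\PP(F_\ell(\psi,a,\eta))^n-O(e^{-(C_0+1)N}).
\]
Letting $n\to\infty$ and then $\ell\to\infty$, we obtain
\[
\limsup_{N\to\infty}-\frac1N\log\PP(F_N(\widetilde\psi,a,3\eta))\leq\liminf_{\ell\to\infty}-\frac1\ell\log\PP(F_\ell(\psi,a,\eta)).
\]
So the rate exists and does not depend on $\psi$.

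The profile $\psi=-x/2$ lies in every $\mathcal P_a$, and for it the event depends only on $a-\eta$. This gives monotonicity and lower semicontinuity. For convexity, repeat the argument with this profile, letting $k$ rise at one rate in a given proportion of the time intervals and at another rate in the rest.
\end{proof}

We now fix the costs in \eqref{eq: abstract}:
\begin{equation}\label{eq: costs}
c(A)=\begin{cases}c_0(v,a)&\text{for a bulk source},\\ \max(b_z^-(a),b_z^+(a))&\text{for a source at }z,\\ b_z^+(a)&\text{for a passive model at }z.\end{cases}
\end{equation}
For a model $A$, let $U_N(A,\eta)$ be the event that
\[
\Phi_N^-[A(0,\cdot)]\leq A+\eta\quad\text{and}\quad\Phi_N^+[A(0,\cdot)]\geq A-\eta\qquad\text{for }t\leq1,\ |x|\leq R+1.
\]
It depends only on the clocks with $|x|\leq2R+1$. It occurs whenever $H_N$, up to a constant, is within $\eta/2$ of $A$ in that region.

\begin{lemma}\label{lem: local upper}
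For every model $A$ and $\kappa>0$, there is $\eta>0$ such that $\PP(U_N(A,\eta))\leq e^{-N(c(A)-\kappa)}$ for all large $N$.
\end{lemma}
\begin{proof}
Every model at a defect has the form $\psi+at$ with $\psi\in\mathcal P_a$. So the bound with $b_z^+(a)$ follows from \eqref{eq: locality} and Lemma \ref{lem: fast}.

It remains to prove the bound with $c_0(v,a)$ or $b_z^-(a)$ when $A=A_{u_-,u_+}$ is a source. By \eqref{eq: locality}, we may replace $U_N$ with
\[
E_N=\{\Phi_N^+[A(0,\cdot)](t,vt)\leq at+2\eta\text{ for all }t\leq1\}.
\]
Fix $n$ and start from the step. Suppose that the translates of $E_N$ by $(j,vj)$ occur for $0\leq j<n$. By Lemma \ref{lem: super}, we may also suppose that $H_N$ satisfies \eqref{eq: two point} up to $o(1)$. Let $m(t)=\sup_{s\leq t}(H_N(s,vs)-as)$ and $j_0=(R+1)/(u_--u_+)$.

If $y=(j,x)$ with $j\geq j_0$ and $|x-vj|\leq R+1$, then the characteristic of $A$ through $y$ left the antishock at a time $s\in[0,j]$. That is, $A(y)=as+d((s,vs),y)$. Hence $H_N(y)\leq A(y)+m(j)+o(1)$, and the translate of $E_N$ gives $m(j+1)\leq m(j)+2\eta+o(1)$. Each earlier unit of time adds at most $1+o(1)$ to $m$. So if $n$ is large enough, then for every $C$ and large $N$,
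\[
\PP(E_N)^n\leq\PP(G_{nN}(1,v)\leq a+3\eta)+e^{-CN}.
\]
Lemma \ref{lem: slow} finishes the proof.
\end{proof}

\section{Large deviations: Upper and lower bounds}\label{sec: ldp}
In this section, we prove the large deviation principle with the rate function defined by \eqref{eq: abstract} and \eqref{eq: costs}. We take $W=10R$.

\begin{proposition}\label{prop: ldp}
In the setting of Theorem \ref{thm: defects}, $H_N$ satisfies a large deviation principle at speed $N$. The rate function is good, equals $\cI(h)$ if $h(0,\cdot)=h_0$, and is infinite otherwise.
\end{proposition}

The subsolutions with initial value $h_0$ form a compact set, and by Lemma \ref{lem: super} $H_N$ is superexponentially close to it. It is therefore enough to prove, for each $h$ in this set, that the events that $H_N$ lies in a shrinking neighbourhood of $h$ have rate $\cI(h)$. A function obtained in this way is automatically lower semicontinuous.

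\subsection{Upper bound}
Let $I_*$ be the supremum, over neighbourhoods $\mathcal U$ of $h$, of $\liminf_N-\frac1N\log\PP(H_N\in\mathcal U)$. We show that $I_*\geq\cI(h)$, and may assume $I_*<\infty$.

We first show that $h$ is tame. Let $p=(t,x)$ with $x\notin Z$ and $D(p)\geq\eps$. For all small $r$, we have $e_h(p,r)\geq\eps r/2$, and the rectangle $[t-r,t]\times[x-Rr,x+Rr]$ avoids the defects. If $H_N$ is close enough to $h$, the clocks in this rectangle realize an event of the form \eqref{eq: concentration}, on scale $rN$ and with $\eps/4$ in place of $\eps$. By independence, any family of such rectangles which is disjoint satisfies $\sum r\leq I_*/\kappa_{\eps/4}$. Apply the $5r$ covering lemma to the balls of radius $(R+1)r$ about these points, with all $r$ below an arbitrarily small threshold. It shows that the part of $\{D\geq\eps\}$ off the defects has finite $\cH$ measure. The defects contribute at most $T|Z|$.

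Now take a network $\Gamma$, numbers $\eps,\kappa>0$, and the compact family of Lemma \ref{lem: cells}. For each model $A$ in it, let $\eta_A$ be given by Lemma \ref{lem: local upper}. The models with the same label, with cost within $\kappa$ of $c(A)$, and within $\eta_A/4$ of $A$ for $t\in[0,1]$ and $|x|\leq W$, form a neighbourhood of $A$. Cover the family by finitely many of these, and take $m$ large.

If $H_N$ is close enough to $h$, then the box of each cell realizes $U_{\delta N}(A,\eta_A)$, where $A$ is the centre of a neighbourhood containing its model. These events are independent. By parts (2) and (3) of Lemma \ref{lem: cells},
\[
I_*\geq c(h;\Gamma)-\eps-2\kappa T|\Gamma|.
\]
Since $\kappa$, $\eps$ and $\Gamma$ are arbitrary, $I_*\geq\cI(h)$.

\subsection{Lower bound}\label{sec: lower}
Suppose $\cI(h)<\infty$, and fix $M$ and $\eps$. Choose a finite $\eps$-net of the region $\{|x|\leq M\}$. Let $\Gamma$ consist of the defects and of the paths given by Lemma \ref{lem: path}, with $t_0=0$, for the points of the net. Apply Lemma \ref{lem: cells} with $m$ so large that $W\delta\leq\eps$ and the error in part (1) is at most $\eps\delta$.

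\emph{The event.} Given the configuration at time $t_j$, we impose the following conditions on the clocks of the next row. Each is an event of Section \ref{sec: local} on scale $\delta N$, translated to the relevant point.
\begin{enumerate}
\item[(a)] Call a source cell \emph{high} if $H_N(p)\geq h(p)+W\delta$ at its base point. At each high cell, require $\Phi^+_{\delta N}[\varphi^\vee](1,v)\leq a+\eps$.
\item[(b)] At each cell at a defect which is not high, write its model as $\psi+at$ and require $F_{\delta N}(\psi,a,\eps)$.
\item[(c)] Consider all $|x|\leq M+RT$ at distance more than $(R+1)\delta$ from the defects and more than $(2R+2)\delta$ from the base points of high cells. Require that the evolution $\Phi^-$ of $h(t_j,\cdot)$ at $(t_{j+1},x)$ is at least $h(t_{j+1},x)-\eps\delta$.
\end{enumerate}
Event (c) has probability tending to one, by \eqref{eq: hydro} and \eqref{eq: two point}. Events (b) and (c) are increasing. The events in (a) use clocks disjoint from each other and from those in (b) and (c). By Lemmas \ref{lem: slow} and \ref{lem: fast}, the condition at a cell has probability at least $e^{-\delta N(c(A)+o(1))}$, whichever of (a) and (b) applies. There are finitely many choices for the set of high cells, so the errors are uniform. By the Harris inequality and the Markov property, all conditions hold in all rows with probability at least
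\[
\exp\big(-N(\cI(h)+\eps+o(1))\big).
\]
By Lemma \ref{lem: super}, we may require in addition that $H_N$ is within $o(1)$ of a subsolution on a large compact set. We show that $H_N$ is then within $C\eps$ of $h$ for $|x|\leq M$, with $C$ depending only on $T$.

\emph{The height is not too low.} Let $m_j$ be the supremum of $(h-H_N)^+(t_j,x)$ over $|x|\leq M+R(T-t_j)$. Since $H_N$ is almost nondecreasing in time and $\partial_th\leq\frac14$, we always have $m_{j+1}\leq m_j+\delta/4+o(1)$.

Now suppose that the row has a cell at every defect. If $x$ is within $(2R+2)\delta$ of the base point of a high cell, then $(H_N-h)(t_j,x)\geq\delta$, because $H_N-h$ is $1$-Lipschitz in space. So $H_N\geq h$ at $(t_{j+1},x)$, whatever the effect of (a). If $x$ is within $(R+1)\delta$ of a defect whose cell is not high, then (b) gives $(h-H_N)(t_{j+1},x)\leq m_j+3\eps\delta+o(1)$. For the remaining $x$, (c) gives the bound $m_j+\eps\delta$. Summing over the rows and using Lemma \ref{lem: cells}(4), we get $m_j\leq(3T+1)\eps+o(1)$ for all $j$.

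\emph{The height is not too high.} Let $\gamma$ be the path to a point of the net, and let $w_j=(H_N-h)(t_j,\gamma(t_j))$. By \eqref{eq: two point} for $H_N$, we always have
\[
w_{j+1}\leq w_j+\int_{t_j}^{t_{j+1}}\sigma_\gamma\,ds+o(1).
\]
If $\gamma$ follows a high cell, then along its segment $H_N$ increases by at most $(a+\eps)\delta$, and $h$ by at least $(a-\eps)\delta$. Hence $w_{j+1}\leq w_j+8\eps\delta+o(1)$. If $\gamma$ follows a source cell which is not high, then $w_j\leq(W+3)\delta$, and so $w_{j+1}\leq(W+4)\delta+o(1)$ regardless of the past. We sum from the last row of this kind, or from time $0$ if there is none. By \eqref{eq: slack}, $H_N-h\leq C\eps$ at the point of the net.

Since $h$ is Lipschitz and $H_N$ is close to a subsolution, both bounds extend to the whole region. This proves Proposition \ref{prop: ldp}.\qed

\section{Identification of the rate function}\label{sec: ident}
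In this section, we compute the costs in the bulk and at a standard reservoir, express the bulk part as an entropy production, and deduce Theorems \ref{thm: main} and \ref{thm: defects}.

\subsection{Time reversal}
For $\rho\in(0,1)$, define the relative entropy and its flux by
\begin{gather*}
\ent_\rho(u)=u\log\frac u\rho+(1-u)\log\frac{1-u}{1-\rho},\\
\flx_\rho(u)=\int_\rho^u\ent_\rho'(w)f'(w)\,dw=\int_\rho^u\frac{f(u)-f(w)}{f(w)}\,dw.
\end{gather*}
The last equality is an integration by parts, using $\ent_\rho''=1/f$. For a weak solution, $\mu_h$ is unchanged if $(\ent,\flx)$ is replaced by $(\ent_\rho,\flx_\rho)$. The same integration by parts shows that the entropy production of an antishock is $J(v,a)\,dt$ on its line, where
\[
J(v,a)=\int_{u_+}^{u_-}\frac{f(w)-vw-a}{f(w)}\,dw>0.
\]

\begin{proposition}\label{prop: explicit}
For every antishock, $c_0(v,a)=J(v,a)$. At a standard left reservoir, the cost of $A_u$, labelled as a source if $u<\frac12$ and as passive otherwise, is $B_\rho(u)$.
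\end{proposition}
\begin{proof}
The product Bernoulli measure of density $\rho$ is stationary on the line. It is also stationary on the half line when \eqref{eq: rho} holds, see \cite[Section 1.2]{He}. Reverse time in this stationary process and exchange particles with holes. The result is an ASEP with the same bulk rates. On the half line its boundary rates are $\widehat\alpha=\alpha(1-\rho)/\rho$ and $\widehat\beta=\beta\rho/(1-\rho)$, whose effective density is $1-\rho$. With $T=1$, heights are transformed, up to a constant, by
\[
\widehat h(t,x)=-h(1-t,x)-x.
\]

By Mogulskii's theorem, the initial profile satisfies a large deviation principle with rate $\int\ent_\rho(u(0,x))\,dx$. Proposition \ref{prop: ldp} holds along every convergent sequence of initial data. By a diagonal argument, its local bounds are therefore uniform over shrinking neighbourhoods of the initial profile. So the rate function of the stationary process is the sum of the initial and dynamical rates. Computing it in both directions of time gives
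\begin{equation}\label{eq: reversal}
\int\ent_\rho(u(0,x))\,dx+\cI(h)=\int\ent_\rho(u(1,x))\,dx+\widehat\cI(\widehat h),
\end{equation}
where hats refer to the reversed process.

Let $A$ be an antishock on the line, with $\rho=\frac12$, or a plane $A_u$ on the half line. Change its initial density for $|x|\geq2$ so that it moves to $\rho$ with slope $\pm\frac14$ and then stays there. Characteristics do not cross before time $2$. We obtain a weak solution $h$ which equals $A$ for $|x|\leq2-t$, and whose density is Lipschitz off the antishock. The second integral in \eqref{eq: reversal} exceeds the first by $J(v,a)$ on the line, and by $\flx_\rho(u)$ on the half line.

On the line, $\cI(h)=c_0(v,a)$. The function $\widehat h$ is locally either a $C^1$ solution or the minimum of two planes of the form $A_w+\text{const}$. So it has $D\equiv0$, and $\widehat\cI(\widehat h)=0$. This proves $c_0=J$.

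On the half line, write $B(u)$ for the cost of $A_u$, and first let $\rho<1$. Then \eqref{eq: reversal} reads
\begin{equation}\label{eq: B symmetry}
B(u)=\flx_\rho(u)+\widehat B(1-u).
\end{equation}
Limit points of the stationary height function have zero cost, so they are weak solutions, and they have density $\rho$. Thus they equal $A_\rho$, and $B(\rho)=0$. Raising $\alpha$ raises $\rho$ and lowers $b^+$. It follows that for every standard reservoir,
\begin{equation}\label{eq: capacity}
b^+(a)=0\qquad\text{for }a\leq f(\min(\rho,\tfrac12)).
\end{equation}
If $u\leq\min(\frac12,1-\rho)$, then \eqref{eq: capacity} for the reversed process gives $\widehat B(1-u)=0$. Hence $B(u)=\flx_\rho(u)=B_\rho(u)$.

Let $\rho<\frac12$. We have covered all $u\leq\frac12$. Since $B(\rho)=0$, the function $b^-$ vanishes above $f(\rho)$, and so $b^+(f(u))=\flx_\rho(u)$ for $\rho\leq u\leq\frac12$. Together with \eqref{eq: capacity}, this gives $B=B_\rho$ on $[\frac12,1]$.

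Let $\frac12\leq\rho<1$. Then $B=0=B_\rho$ on $[\frac12,1]$ by \eqref{eq: capacity}. For $1-\rho<u<\frac12$, the previous case applies to the reversed process, and \eqref{eq: B symmetry} gives
\[
B(u)=\flx_\rho(u)+\flx_{1-\rho}(u)=\int_u^{1-u}\frac{f(w)-f(u)}{f(w)}\,dw=B_\rho(u).
\]

Finally, let $\rho=1$. Then $b^+=0$, and for $u<\frac12$ we have $B_1(u)=J(0,f(u))$. Lowering $\alpha$ lowers $b^-$, so $B(u)\geq\lim_{\rho\uparrow1}B_\rho(u)=B_1(u)$. Conversely, $A_u$ is the limit of the antishocks $A_{1-u,u}(t,x-\eps)$, which have cost $J(0,f(u))$. Changing the initial height by at most $\eps$ changes $H_N$ by at most $\eps$, so Proposition \ref{prop: ldp} gives $B(u)\leq B_1(u)$.
\end{proof}

\subsection{Entropy production}
We begin with three observations. First, suppose that weak solutions $h_n$ converge to a weak solution $h$. Then $u_n$ and $u_n^2=u_n-f(u_n)$ converge weakly to $u$ and $u^2$. So $u_n\to u$ in $L^2_{\rm loc}$, and $\mu_{h_n}\to\mu_h$ as distributions.

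Second, let $\Sigma=(\ent,\flx)$ and $\nabla=(\partial_t,\partial_x)$. For two weak solutions,
\begin{equation}\label{eq: Chebyshev}
\nabla(h_2-h_1)\cdot(\Sigma(u_1)-\Sigma(u_2))=(u_1-u_2)\int_{u_2}^{u_1}\ent'f'-\int_{u_2}^{u_1}\ent'\int_{u_2}^{u_1}f'\leq0.
\end{equation}
This is Chebyshev's integral inequality, as $\ent'$ increases and $f'$ decreases. It holds equally for $(\ent_\rho,\flx_\rho)$.

Third, if $\mu_{h_i}\leq\nu_i$ for positive measures $\nu_1,\nu_2$, then
\begin{equation}\label{eq: min}
\mu_{\min(h_1,h_2)}\leq\nu_1+\nu_2.
\end{equation}
To see this, take a test function $\chi\geq0$ and a smooth nondecreasing $\Theta$ with values in $[0,1]$. Test the two hypotheses against $\chi\Theta(h_2-h_1)$ and $\chi(1-\Theta(h_2-h_1))$, and add. The term containing $\Theta'$ can be dropped by \eqref{eq: Chebyshev}. Then let $\Theta$ tend to the indicator of $(0,\infty)$.

\begin{proposition}\label{prop: JV}
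If $I_{JV}(h)<\infty$, then $h$ is tame. If $h$ is tame, then $\cI_{\rm bulk}(h)=I_{JV}(h)$.
\end{proposition}
\begin{proof}
\emph{Tameness.} Suppose $I_{JV}(h)<\infty$. By the Riesz representation theorem, $\mu_h\leq\nu$ for a positive measure $\nu$ on $\Omega$ of mass $I_{JV}(h)$. Rescale a rectangle avoiding the defects to $Q=[0,1]\times[-2,2]$.

We claim that if $w,\eta\in(0,1)$, $h(0,\cdot)\geq A_w(0,\cdot)$ on $[-2,2]$ and $h(1,0)\leq A_w(1,0)-\eta$, then $\nu(Q)\geq\eta^3/8$. Let $g=(A_w-h)^+$ and $\chi=(1-t)(2-t-|x|)^+$. Test $\mu_h\leq\nu$ against $\chi\Theta(g)$, where $\Theta$ vanishes near $0$, using the pair $(\ent_w,\flx_w)$. The term with $\Theta'$ can again be dropped by \eqref{eq: Chebyshev}. We have $|\flx_w|\leq\ent_w$, and $-\partial_t\chi-|\partial_x\chi|=(2-t-|x|)^+$. Therefore
\[
\int_0^1\int_{-1/2}^{1/2}\ent_w(u)\mathbf 1_{g>0}\,dx\,dt\leq4\nu(Q).
\]
The integrand is at least $2(u-w)^2\mathbf 1_{g>0}\geq2(\partial_tg)^2$. For $|x|\leq\eta/2$, the function $g(\cdot,x)$ rises from $0$ to at least $\eta/2$. The claim follows from the Cauchy--Schwarz inequality.

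Now suppose only that $e_h((1,0),1)\geq\eps$. By mollifying the Hopf--Lax evolution of $h(0,\cdot)$, we obtain a smooth subsolution $\zeta$ within $\eps/4$ of it, with second derivatives at most $C/\eps$. The quantity $\max_{|x|\leq2(1-t)}(\zeta-h)(t,x)$ increases by at least $\eps/2$ on $[0,1]$. So if $1/\delta$ is an integer, it increases by at least $\eps\delta/2$ on some interval $[t,t+\delta]$. Let $x$ be a maximizer at time $t+\delta$, choose $w\in(0,1)$ within $\eps/100$ of $-\partial_x\zeta(t,x)$, and take $\delta$ to be a small multiple of $\eps^2$. By Taylor's theorem, the claim applies on $[t,t+\delta]\times[x-2\delta,x+2\delta]$ with $\eta=\eps/4$, after rescaling and adding a constant. So $\nu(Q)$ is bounded below by a positive function of $\eps$.

Undoing the scaling, every point off the defects with $D\geq2\eps$ is the centre of arbitrarily small balls whose $\nu$-measure is at least a fixed multiple of their radius. The $5r$ covering lemma shows that $h$ is tame.

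\emph{The inequality $\cI_{\rm bulk}\leq I_{JV}$.} Fix a compact family of antishocks and $\kappa>0$. By the first observation, a weak solution close enough to one of them on $(0,1)\times(-W,W)$ has positive entropy production at least $J(v,a)-\kappa$ there. Summing over the bulk cells of Lemma \ref{lem: cells} gives the inequality.

\emph{The inequality $I_{JV}\leq\cI_{\rm bulk}$.} Let $h$ be tame. For an antishock $A$ and $y=(t,x)$ with $t\geq0$, define
\begin{equation}\label{eq: Y}
Y_{A,\delta}(y)=\min_{0\leq s\leq\min(t,\delta)}\big(as+d((s,vs),y)\big).
\end{equation}
Up to time $\delta$ this is $\max_{u\in[0,u_+]\cup[u_-,1]}A_u$, an antishock between two rarefaction fans. Afterwards the antishock opens into a third fan. So $Y_{A,\delta}$ is a weak solution, with entropy production $J(v,a)\,dt$ on the segment and zero elsewhere.

Take the net, network and cells of Section \ref{sec: lower}. Start with $k=S_t[h(0,\cdot)]$, and go through the source cells in order of time. At a cell with base point $p$, replace $k$ at later times by
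\[
\min\big(k,\ k(p)+Y_{A,\delta}(\cdot-p)\big).
\]
By \eqref{eq: two point}, this changes $k$ only in the cone of points which can be reached from $p$ by a path. The result is again a weak solution. Initially $k$ is an entropy solution, so $\mu_k\leq0$. We can apply \eqref{eq: min} away from the point $p$, and a single point is removable in an inequality for the divergence of a bounded vector field. Segments at defects lie outside $\Omega$. So by Lemma \ref{lem: cells}(3), the final function satisfies $I_{JV}(k)\leq\cI_{\rm bulk}(h)+\eps$.

By \eqref{eq: two point} and Lemma \ref{lem: cells}(1), $h\leq h(p)+Y_{A,\delta}(\cdot-p)+\eps\delta$ at later times. Induction over the rows gives $k\geq h-\eps T$. On the other hand, $k$ increases by at most $a\delta$ along the segment of every source cell. As in Section \ref{sec: lower}, \eqref{eq: slack} then gives $k\leq h+C\eps$ for $|x|\leq M$. Letting $\eps\to0$ and $M\to\infty$, the first observation gives $I_{JV}(h)\leq\cI_{\rm bulk}(h)$.
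\end{proof}

\subsection{Proofs of Theorems \ref{thm: main} and \ref{thm: defects}}
\begin{proof}[Proof of Theorem \ref{thm: defects}]
Apply Proposition \ref{prop: ldp} to the local system of $z$. By the contraction principle, $G_N(1,0)$ satisfies a large deviation principle, with a rate function $b_z$ which is infinite outside $[0,\frac14]$. We have $b_z\geq b_z^-$ by the definition of $b^-_z$. We have $b_z\geq b_z^+$ by Jensen's inequality, since $\cI(h)\geq\int_0^1b_z^+(\partial_th(t,0))\,dt$. Let $Y_a$ be the function \eqref{eq: Y} with $v=0$ and $\delta=1$, which for $a=\frac14$ is the ordinary fan. It has cost at most $\max(b_z^-(a),b_z^+(a))$. Hence
\[
b_z=\max(b_z^-,b_z^+)\qquad\text{on }[0,\tfrac14].
\]
This function is convex. It has a zero, so the monotonicity of $b_z^\pm$ gives $b_z^+(a)=\min_{a'\geq a}b_z(a')$. The formula for $I$ now follows from Propositions \ref{prop: ldp} and \ref{prop: JV} and the remark after Lemma \ref{lem: blow up}.

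It remains to show that the zero is unique. By restarting from the step, the current through bond $0$ is subadditive in time. Kingman's theorem gives $G_N(t,0)\to a_zt$ for a constant $a_z$. Bounding the current by a sum over long independent blocks shows that $b_z>0$ above $a_z$.

Every limit point $h$ of $G_N$ has $\cI(h)=0$ and $h(t,0)=a_zt$. Since $J>0$, a path spends no time in $\{D>0\}$ away from the defect. Applying Lemma \ref{lem: path} and considering the last visit of the path to the defect gives $h\geq Y_{a_z}$, while \eqref{eq: two point} gives $h\leq Y_{a_z}$. To first order at $(\frac12,0)$, this function has the form $\psi+a_zt$ with $\psi\in\mathcal P_{a_z}$. Looking at a small box there, we find that $\PP(F_\ell(\psi,a_z,\eta))\to1$ as $\ell\to\infty$, for every $\eta>0$. The losses have bounded exponential moments of all orders, so for large $\ell$ Lemma \ref{lem: blocks} applies with $\QQ=\PP$ and $k=\psi+a_zt$. Since $\varphi^\vee\geq\psi$, it shows that $b_z>0$ below $a_z$.
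\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main} and Corollary \ref{cor: current}]
If $I_{JV}(h)<\infty$, then $h$ is tame. By Lemma \ref{lem: blow up}, for almost every $t$ it has a unique blow-up $A_u$ at $(t,0)$, and this point is a source exactly when $u<\frac12$. So the boundary density exists, and by Proposition \ref{prop: explicit} its cost is $B_\rho(u)$. The right end follows by symmetry. Finally, $b_0(f(u))=B_\rho(u)$ for $u\leq\frac12$, where at $u=\frac12$ we use $b_0^-(\frac14)=0$. Evaluating the integral gives the corollary.
\end{proof}

\section{The stationary measure}\label{sec: static}
In this section, we prove Theorem \ref{thm: static}. We first show that solutions of zero cost relax to $\varphi_*$.

\begin{lemma}\label{lem: relax}
Under the assumptions of Theorem \ref{thm: static}, $\|h(T,\cdot)-\varphi_*\|\to0$ as $T\to\infty$, uniformly over all initial profiles and all $h$ with $I(h)=0$.
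\end{lemma}
\begin{proof}
Along a path, let $\mathcal L=a_z$ when the path is at a defect $z$, and let $\mathcal L=L(\gamma')$ otherwise. If $I(h)=0$, then $\partial_th(t,z)\leq a_z$ for almost every $t$, with equality at sources. Also, paths spend no time in $\{D>0\}$ away from the defects. So the increment of $h$ along any path is at most $\int\mathcal L$, and the paths of Lemma \ref{lem: path} come within $2\eps T$ of equality. Put $w=h-\varphi_*-a_*t$. Then
\[
w(T,x)=\inf_{\gamma(T)=x}\big(w(0,\gamma(0))+\mathcal A(\gamma)\big),\qquad \mathcal A(\gamma)=\int\Big(\mathcal L-a_*-\frac d{dt}\varphi_*(\gamma(t))\Big)dt,
\]
and the integrand is nonnegative.

If $a_*=\frac14$, then $\mathcal A(\gamma)=\frac14\int(\gamma')^2$, so $w(T,\cdot)$ oscillates by at most $1/(4T)$ for $T\geq1$.

Otherwise, let $a'>a_*$ be the smallest of $\frac14$ and the $a_z$ with $z\neq z_*$. Since $L(v)\geq\frac14-\frac v2$, a path which avoids $z_*$ for a time $\tau$ has $\mathcal A\geq(a'-a_*)\tau-2$. On the other hand, a path can reach $z_*$ with bounded $\mathcal A$, wait there with $\mathcal A=0$, and travel to any $x$ at speed $f'(u_*)$ with $\mathcal A=0$. The oscillation of $w(0,\cdot)$ is at most $1$. So near-minimizers reach $z_*$ within a bounded time, and for large $T$ the infimum does not depend on $x$.
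\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: static}]
Under the graphical construction, the distance between two height profiles never increases. Fix $\eps>0$. Apply Lemma \ref{lem: relax} and Theorem \ref{thm: defects} to a finite net of initial profiles. We obtain $T_0,\kappa>0$ such that for large $N$ and every initial configuration,
\[
\PP(\|H_N(T_0,\cdot)-\varphi_*\|\geq\eps)\leq e^{-\kappa N}.
\]
Let $\PP_*$ be the law of the process started from a discretization of $\varphi_*$, and let $\mathcal B_\eps$ be the ball of radius $\eps$ about $\varphi$. Running the stationary process for time $T_0+T$ gives, for every $T$,
\[
\pi_N(\mathcal B_{3\eps})\geq\tfrac12\PP_*(H_N(T,\cdot)\in\mathcal B_\eps).
\]
Now run it for time $nT_0$, and decompose according to the first of the times $T_0,\dots,(n-1)T_0$ at which it is within $\eps$ of $\varphi_*$. This gives
\[
\pi_N(\mathcal B_\eps)\leq e^{-(n-1)\kappa N}+\sum_{j=1}^{n-1}\PP_*(H_N(jT_0,\cdot)\in\mathcal B_{3\eps}).
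\]
Apply Theorem \ref{thm: defects} to both bounds, optimize over $T$, and let $n\to\infty$ and then $\eps\to0$. We find that shrinking balls about $\varphi$ have rate $V(\varphi)$. The space of profiles modulo constants is compact, so this is the large deviation principle.
\end{proof}

\end{document}
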